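# Recycling Lost Information, Unilateral Isomorphism, and Its Failure for Bernoulli Processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study isomorphisms of stationary processes that compute the present output from the present and past input only. We show that any two weak Bernoulli processes with the same finite entropy, and in particular any two mixing finite Markov chains with the same entropy, are related by such an isomorphism. The information that a causal coupling loses on one stretch of time is stored in a uniform random variable, which is independent of the output and drives the coupling on the next stretch. Finally, we construct a finite-valued Bernoulli process that has no independent generator measurable with respect to its past. Thus the Friedman–Ornstein theorem has a unilateral version, whereas Ornstein's theorem does not.

**Mathematics Subject Classification** 37A35 · 60G10

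## 1 Introduction

Entropy classifies Bernoulli processes up to isomorphism, but the code that turns one such process into another may have to consult the future of its input. This is so in Ornstein's theorem [14], and in the theorem of Friedman and Ornstein [8] on weak Bernoulli processes, a class that contains the mixing Markov chains. In contrast, Sinai's theorem [17], which produces i.i.d. factors rather than isomorphisms, holds with codes that use only the present and the past. Such codes are called *unilateral*. (Definitions are collected in Sect. 2.)

Let $Y$ be a stationary process with natural filtration $(\mathcal G_t)$, and let $X$ be the output of a code, with natural filtration $(\mathcal F_t)$. The code is a unilateral isomorphism precisely when
$$\mathcal F_t\subseteq\mathcal G_t\quad\text{for all }t,\qquad\qquad \mathcal F_\infty=\mathcal G_\infty .$$
The filtration shrinks, yet whatever is withheld is eventually handed over. Does the isomorphism theorem hold in this form?

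Ornstein and Weiss [15] gave a new proof of Sinai's theorem. Propp [16], extending their work, showed that a mixing Markov chain is a unilateral factor of every ergodic process of equal or greater entropy; these factor maps are not asserted to be invertible. Del Junco [5] obtained a unilateral isomorphism, even a finitary one, between two i.i.d. processes. To our knowledge, the question has remained open beyond that case, even for Markov chains. Our first main result, Theorem 3.1, answers it affirmatively for all weak Bernoulli processes. As a consequence, Propp's theorem extends to all weak Bernoulli targets.

One step of the proof resembles a construction of Kardaras and Ruf [10, Sect. 6]. They assemble the information lost in passing from a Brownian motion to its Lévy transform into uniform random variables. These are independent of the entire smaller filtration but known early in the larger one, so quantile transforms can turn them into later events with prescribed laws. In Sect. 4 we treat the information lost by a causal coupling in a similar way, and feed it back into the coupling. When the entropies agree, the amount recovered matches the amount consumed, so that a long run of the coupling becomes almost deterministic in both directions. Sect. 5 makes this construction stationary.

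One may then ask whether the weak Bernoulli property can be relaxed to the Bernoulli property. It cannot, even when the target is i.i.d. Our second main result, Theorem 6.1, exhibits a Bernoulli process for which no i.i.d. factor given by Sinai's theorem is a generator.

Several of our tools have a history. The passage between words and subintervals of $[0,1)$ is the interval algorithm of Han and Hoshi [9]. Recovering spent randomness is known in data compression as bits-back coding; see Frey and Hinton [7] and, for its chained form, Townsend et al. [18]. The category argument in a space of joinings is due to Burton and Rothstein (see Burton et al. [3]), and was used for unilateral codes in [16]. We do not consider finitary isomorphisms of Markov chains, for which see Keane and Smorodinsky [11], or codes that are unilateral in both directions, for which see Ashley et al. [1].

## 2 Notation, Definitions, and Classical Facts

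A *process* is a stationary sequence $X=(X_t)_{t\in\mathbb Z}$ with values in a countable set and with $H(X_0)<\infty$. Its entropy rate is $h(X)$, logarithms are natural, and $\theta$ is the shift. We write $X_I=(X_t)_{t\in I}$, and use $X_{\le t}$ and $X_{>t}$ similarly. The total variation distance, taken as a supremum over events, is $\|\cdot\|$. *Noise* means auxiliary randomness independent of everything introduced before.

The source $Y$ has law $\nu$ and the target $X$ has law $\mu$. We write $\mu_n$ for the law of $X_{[1,n]}$, and $\mu^\pi$ for the conditional law of $X_{>0}$ given $X_{\le0}=\pi$, with marginals $\mu^\pi_n$. We use the version built from one-step conditional probabilities, so that the chain rule holds for every $\pi$. For an i.i.d. process we take it independent of $\pi$. The same notation applies to $\nu$.

**Definition 2.1.** A *code* from $Y$ to $X$ is a measurable map $\phi$, commuting with $\theta$, that carries $\nu$ to $\mu$. It is *unilateral* if $\phi(Y)_0$ is a.e. a function of $Y_{\le0}$, and an *isomorphism* if $Y$ is a.e. a function of $\phi(Y)$. A process is *Bernoulli* if it is isomorphic to an i.i.d. process.

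**Definition 2.2.** Set
$$\beta_X(k)=\mathbb E\,\big\|\mathbb P[X_{>k}\in\cdot\mid X_{\le0}]-\mathbb P[X_{>k}\in\cdot\,]\big\|,$$
$$\gamma_X(L)=\mathbb E\,\big\|\mathbb P[X_{>L}\in\cdot\mid X_{\le L}]-\mathbb P[X_{>L}\in\cdot\mid X_{[1,L]}]\big\|.$$
The process $X$ is *weak Bernoulli* (or absolutely regular) if $\beta_X(k)\to0$.

A weak Bernoulli process has trivial tail sigma-algebra $\bigcap_t\sigma(X_{\le t})$. In particular it is ergodic, and it is constant if its entropy vanishes. We use the following classical results.

**Theorem 2.3.** *Let $Y$ be an ergodic process.*

1. *(Shannon–McMillan; see Chung [4].) $-n^{-1}\log\nu_n(Y_{[1,n]})\to h(Y)$ in probability.*
2. *(Rokhlin; see [14].) If $h(Y)>0$, then for all $N$ and $\varepsilon>0$ there is a set $C$ such that $C,\theta C,\dots,\theta^{N-1}C$ are disjoint and $N\nu[C]>1-\varepsilon$.*
3. *(Sinai [17]; see also [15].) There is a unilateral code from $Y$ to every finite-valued i.i.d. process of entropy at most $h(Y)$.*
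4. *(Ornstein [14].) If $Y$ is the image of an i.i.d. process under a code, then $Y$ is Bernoulli.*

The next fact is essentially contained in Ledrappier [12].

**Lemma 2.4.** *If $X$ is weak Bernoulli, then $\gamma_X(L)\to0$.*

*Proof.* Let $\mathbb Q$ be the product of the laws of $X_{\le0}$ and $X_{>0}$, and let $\mathcal N$ be a $\mathbb Q$-null set. For a word $a$ of length $k$, put $p_a(z)=\mathbb P[X_{[1,k]}=a\mid X_{>k}=z]$. The set
$$\mathcal N'=\{(\pi,z):\ (\pi,az)\in\mathcal N\text{ and }p_a(z)>0\text{ for some }a\}$$
is null for the product of the laws of $X_{\le0}$ and $X_{>k}$, since there are countably many words. As $p_{X_{[1,k]}}(X_{>k})>0$ a.e., we get
$$\mathbb P[(X_{\le0},X_{>0})\in\mathcal N]\le\mathbb P[(X_{\le0},X_{>k})\in\mathcal N']\le\beta_X(k)\longrightarrow0 .$$
Hence the law of $X$ has a density $D$ with respect to $\mathbb Q$. Then $2\gamma_X(L)=\mathbb E_{\mathbb Q}\big|D-\mathbb E_{\mathbb Q}[D\mid X_{>-L}]\big|$, which tends to zero by martingale convergence. ∎

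A coupling $(Y,X)$ of two random sequences, finite or infinite, is *causal* if $X_{\le t}$ and $Y_{>t}$ are conditionally independent given $Y_{\le t}$, for every $t$. This holds whenever each $X_t$ is computed from $Y_{\le t}$ and noise. A causal coupling of words has *lead* $L\ge0$ if $X_{[1,L]}$ is independent of $Y$.

Bounds of the following kind are due to Beiglböck and Zona [2, Sect. 3]; see also Völlering [19]. We include the short proof.

**Lemma 2.5.** *Let $R$ and $Q$ be laws on words of length $n$, and let $Z\sim R$. One can compute $Z'\sim Q$ causally from $Z$ and noise, measurably in $(R,Q)$, so that $\mathbb P[Z'\ne Z]\le2\sqrt{\|R-Q\|}$.*

*Proof.* Let $R(a)$ and $Q(a)$ be the probabilities of starting with the word $a$. Let $m(a)$ be the minimum of $Q/R$ over all prefixes of $a$, including the empty one, and put $S(a)=m(a)R(a)\le Q(a)$. (If $R(a)=0$, put $S(a)=0$.)

Take a uniform noise variable $U$, and let $\tau$ be the first $t$ with $m(Z_{[1,t]})<U$. Set $Z'_t=Z_t$ for $t<\tau$. For $t\ge\tau$, given $Z'_{[1,t)}=a$, choose $Z'_t=x$ with probability proportional to $Q(ax)-S(ax)$.

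We have $\mathbb P[Z'_{[1,t]}=ax,\ \tau>t]=S(ax)$. If $Z'_{[1,t)}$ has the correct law, then
$$\mathbb P[Z'_{[1,t)}=a,\ \tau\le t]=\sum_x\big(Q(ax)-S(ax)\big).$$
Hence $Z'\sim Q$ by induction.

Put $\delta=\|R-Q\|$. For $u<1$, the set $\{m<u\}$ is a disjoint union of cylinders on which $Q\le uR$. Thus $(1-u)R[m<u]\le\delta$, and
$$\mathbb P[\tau\le n]\le\int_0^1\min\Big(1,\frac{\delta}{1-u}\Big)\,\mathrm du=\delta\log\frac{\mathrm e}{\delta}\le2\sqrt\delta.\qquad∎$$

The couplings of $\nu$ and $\mu$ form a compact metrisable set under convergence on *cylinder events*, that is, events depending on finitely many coordinates. A coupling $\lambda$ is causal if and only if
$$\mathbb E_\lambda\big[\mathbf 1_D\,(g-\mathbb E_\nu[g\mid Y_{\le t}])\big]=0$$
for all $t$, all cylinder events $D\in\sigma(X_{\le t})$, and all bounded functions $g$ of $Y$. The marginal $\nu$ is fixed and cylinder functions are dense in $L^1(\nu)$, so the left side is continuous in $\lambda$. Causal couplings therefore form a closed convex set.

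We write $\mathcal C$ for the compact set of shift-invariant causal couplings. It contains $\nu\otimes\mu$.

## 3 Unilateral Isomorphism of Weak Bernoulli Processes

### 3.1 The isomorphism theorem

**Theorem 3.1.** *Let $Y$ and $X$ be weak Bernoulli processes with $h(Y)=h(X)$. Then there is a unilateral isomorphism from $Y$ to $X$.*

The theorem follows quickly from the next approximation result, which is proved in Sects. 4 and 5.

**Proposition 3.2.** *Let $Y$ and $X$ be weak Bernoulli with $h(Y)=h(X)>0$, and suppose that one of them is i.i.d. Let $(V,V^*)$ stand for either $(Y,X)$ or $(X,Y)$. For all $\lambda\in\mathcal C$, $\varepsilon\in(0,1)$ and $w\in\mathbb N$, there exist $\lambda'\in\mathcal C$ and a function $f$ of finitely many coordinates such that*
$$\lambda'[V_0^*\ne f(V)]\le5\varepsilon,\qquad|\lambda'[D]-\lambda[D]|\le5\varepsilon$$
*for all events $D$ depending only on the coordinates in $[0,w)$.*

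*Proof of Theorem 3.1.* If the entropy vanishes, both processes are constant. Otherwise, insert between them a finite-valued i.i.d. process of the same entropy. Since unilateral isomorphisms compose, we may assume that $Y$ or $X$ is i.i.d.

Fix $j\in\mathbb N$ and one of the two choices of $(V,V^*)$. Consider the set of $\lambda\in\mathcal C$ such that $\lambda[V^*_0\ne f(V)]<1/j$ for some function $f$ of finitely many coordinates. This set is open, and it is dense by Proposition 3.2. By Baire's theorem, some $\lambda$ belongs to all these sets.

Under $\lambda$, each of $X$ and $Y$ is a function of the other. Moreover, causality gives
$$\mathbf 1_{\{X_0=x\}}=\lambda[X_0=x\mid Y]=\lambda[X_0=x\mid Y_{\le0}].$$
Hence $\lambda$ is the graph of a unilateral isomorphism. ∎

### 3.2 Consequences and limitations

**Corollary 3.3.** *Let $X$ be weak Bernoulli and $Y$ ergodic. There is a unilateral code from $Y$ to $X$ if and only if $h(Y)\ge h(X)$.*

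*Proof.* Codes do not increase entropy. For the converse, use Theorem 2.3(3) to reach an i.i.d. process of entropy $h(X)$, and then apply Theorem 3.1. ∎

**Corollary 3.4.** *The one-sided shifts of two weak Bernoulli processes with the same entropy are factors of each other, by maps that induce isomorphisms of the natural extensions.*

*Proof.* The coefficient $\beta(k)$ is the distance between the joint law of $(X_{\le0},X_{>k})$ and the product of its marginals, so it is unchanged by time reversal. Apply Theorem 3.1, in both directions, to the reversed processes. ∎

**Remark 3.5.** The inverse of the code in Theorem 3.1 cannot in general be unilateral as well. The i.i.d. processes with marginals $(\frac14,\frac14,\frac14,\frac14)$ and $(\frac12,\frac18,\frac18,\frac18,\frac18)$ have equal entropy, but their filtrations cannot coincide: one splits into four atoms at each step and the other into five.

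Nor can the code in general be finitary, since del Junco and Rahe [6] constructed a weak Bernoulli process that is not a finitary image of any i.i.d. process. We do not know whether it can be made finitary for Markov chains.

## 4 Recycling the Lost Information

Throughout this section, $Y$ and $X$ are ergodic with common entropy $h>0$. Set $c=\lceil1+5/h\rceil$, fix $M\in\mathbb N$, and put
$$m=M+2c,\qquad\mathcal M=\{c+1,\dots,c+M\}.$$

**Proposition 4.1.** *Let $\Lambda$ be a causal coupling of $\nu_n$ and $\mu_n$ with lead $L$. From independent words $Y^1,\dots,Y^m\sim\nu_n$ and noise, one can compute independent words $X^1,\dots,X^m\sim\mu_n$ with the following properties.*

1. *$(Y^i,X^i)\sim\Lambda$ for each $i\in\mathcal M$.*
2. *$X^i_{[1,t]}$ is a function of the noise, of $Y^1,\dots,Y^{i-1}$, and of $Y^i_{[1,t]}$. The last argument is not needed when $t\le L$.*
3. *There are deterministic maps $F$ and $G$ such that*
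$$(X^i)_{i\in\mathcal M}=F(Y^1,\dots,Y^m),\qquad(Y^i)_{i\in\mathcal M}=G(X^1,\dots,X^m)$$
*with probability tending to one as $n\to\infty$, uniformly in $\Lambda$.*

*Proof.* We consider only words of positive probability, and all intervals are closed on the left and open on the right.

*One step.* For each word $y$, partition $[0,1)$ into intervals $I(y,x)$ of lengths $\Lambda(y,x)/\nu_n(y)$. Do this by subdividing first according to $x_1$, then according to $x_2$, and so on. By causality, the interval corresponding to a prefix $x_{[1,t]}$ depends on $y$ only through $y_{[1,t]}$. It does not depend on $y$ at all if $t\le L$. For each word $x$, partition $[0,1)$ in any way into intervals $J(x,y)$ of lengths $\Lambda(y,x)/\mu_n(x)$.

Define $\Phi(y,u)=(x,v)$, where $x$ is determined by $u\in I(y,x)$, and $v$ is the image of $u$ under the increasing affine map from $I(y,x)$ onto $J(x,y)$. Then $\Phi$ is a bijection that carries $\nu_n\otimes\mathrm{Leb}$ to $\mu_n\otimes\mathrm{Leb}$. Thus $v$ records what is lost in passing from $(y,u)$ to $x$, and it is uniform and independent of $x$. On $I(y,x)$, the slope of $u\mapsto v$ is
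$$\nu_n(y)/\mu_n(x).\tag{4.1}$$

*The chain.* Draw $X^1,\dots,X^c$ from noise. Partition $[0,1)$ into intervals whose lengths are the probabilities of $\nu_n^{\otimes c}$, and draw $U_c$ uniformly from the interval labelled $(Y^1,\dots,Y^c)$. Then $U_c$ is uniform on $[0,1)$. Set
$$(X^i,U_i)=\Phi(Y^i,U_{i-1}),\qquad i\in\mathcal M.$$
By induction, $X^1,\dots,X^i,U_i$ are independent, $U_i$ is uniform, and $Y^{i+1}$ is independent of all of them. Finally, partition $[0,1)$ according to $\mu_n^{\otimes c}$, and let $(X^{c+M+1},\dots,X^m)$ be the label of the interval containing $U_{c+M}$. The output has law $\mu_n^{\otimes m}$, and properties 1 and 2 hold.

*Determinism.* With probability tending to one, uniformly in $\Lambda$, the following all hold.

* For all $i\le m$, both $\log\nu_n(Y^i)$ and $\log\mu_n(X^i)$ are within $n/(2m)$ of $-nh$. This is Theorem 2.3(1).
* For $i\in\mathcal M$, we have $\Lambda(Y^i,X^i)\ge\mathrm e^{-n}\nu_n(Y^i)\mu_n(X^i)$. Each of these fails with probability at most $\mathrm e^{-n}$.
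* For $i\in\mathcal M$, the distance from $U_{i-1}$ to the endpoints of $I(Y^i,X^i)$ exceeds $\mathrm e^{-n}$ times the length of this interval. Each of these fails with probability at most $2\mathrm e^{-n}$.

On this event, $I(Y^i,X^i)$ and $J(X^i,Y^i)$ have length at least $\mathrm e^{-(h+2)n}$. So $U_{i-1}$ and $U_i$ are farther than $\mathrm e^{-(h+3)n}$ from their respective endpoints. Every product of consecutive slopes (4.1) lies in $[\mathrm e^{-n},\mathrm e^n]$; here the equality of the entropies is used. The first and last labelled intervals have length at most $\mathrm e^{-chn+n/2}\le\mathrm e^{-(h+4)n}$.

Let $F$ run the chain with $U_c$ replaced by the left endpoint of the interval labelled $(Y^1,\dots,Y^c)$. On the above event, induction shows that the perturbed chain stays within $\mathrm e^{-(h+3)n}$ of the true one. It therefore visits the same intervals and produces the same words.

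Let $G$ run $\Phi^{-1}$ backwards from the left endpoint of the interval labelled $(X^{c+M+1},\dots,X^m)$. The same argument applies to $G$. ∎

## 5 Proof of Proposition 3.2

The assumptions of Proposition 3.2 are now in force. We distinguish the case where $Y$ is i.i.d. from the case where it is not; in the latter, $X$ is i.i.d.

### 5.1 Restarting a causal coupling

**Lemma 5.1.** *For $1\le L<n$, there is a causal coupling $\Lambda$ of $\nu_n$ and $\mu_n$ whose restriction to $(L,n]$ is within $3\sqrt{\gamma_Y(L)}$ of that of $\lambda$. If $Y$ is i.i.d., it has lead $L$.*

*Proof.* By causality, $\lambda$ can be generated as follows. Draw $(Y,X)_{\le L}$. Then draw $Y_{>L}$ from its conditional law given $Y_{\le L}$. Finally, draw each $X_t$ with $t>L$ in turn from its conditional law given $(Y_{\le t},X_{<t})$.

Given an input $Y_{[1,n]}\sim\nu_n$, draw a fictitious past $(\tilde Y,\tilde X)_{\le L}$ from $\lambda$. If $Y$ is i.i.d., draw it independently of the input. Otherwise, draw it conditionally on $\tilde Y_{[1,L]}=Y_{[1,L]}$. For $L<t\le n$, put $\tilde Y_t=Y_t$ and draw $\tilde X_t$ as above.

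In the first case $(\tilde Y,\tilde X)_{\le n}$ has the law prescribed by $\lambda$, and we output $\tilde X_{[1,n]}$.

In the second case its law is within $\gamma_Y(L)$ of that law. Form a word from $L$ fresh symbols with law $\mu_1$, followed by $\tilde X_{(L,n]}$. This word is causal in the input. As $X$ is i.i.d., its law is within $\gamma_Y(L)$ of $\mu_n$. Correct it with Lemma 2.5. The total error is at most $\gamma_Y(L)+2\sqrt{\gamma_Y(L)}\le3\sqrt{\gamma_Y(L)}$. ∎

### 5.2 Blocks with exact conditional laws

Fix $k\in\mathbb N$ and put $N=m(n+k)$. Divide $[1,N]$ into $m$ *slots* $S_1,\dots,S_m$ of length $n$, each preceded by a *gap* of length $k$. Apply Proposition 4.1 to the coupling of Lemma 5.1, with lead $0$ if $Y$ is not i.i.d. Let $\Gamma$ be the resulting law of $(Y^i,X^i)_{i\le m}$, and set
$$\eta=2\sqrt{m\beta_Y(k)}+m\Big(\beta_X(k)+2\sqrt{\gamma_X(L)}\Big).$$

**Lemma 5.2.** *Given a source past $\varrho$, a target past $\pi$ and an input $Y_{[1,N]}\sim\nu^\varrho_N$, one can compute causally, with noise, an output $X_{[1,N]}\sim\mu^\pi_N$ such that the law of $(Y_{S_i},X_{S_i})_{i\le m}$ is within $b$ of $\Gamma$. Here $b\in[0,1]$ is a function of $\varrho$ alone or of $\pi$ alone, and its mean under the stationary law is at most $\eta$.*

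*Proof.* Suppose first that $Y$ is not i.i.d. Let $R^\varrho$ be the law of $(Y_{S_i})_{i\le m}$. Comparing one slot at a time shows that $\|R^\varrho-\nu_n^{\otimes m}\|$ has mean at most $m\beta_Y(k)$.

Use Lemma 2.5 to produce a substitute input with law $\nu_n^{\otimes m}$, and apply Proposition 4.1 to it. Place the resulting words in the slots, and fill the gaps with fresh symbols of law $\mu_1$. The output is i.i.d., as required. By Jensen's inequality we may take $b=\min\big(1,2\|R^\varrho-\nu_n^{\otimes m}\|^{1/2}\big)$.

Suppose now that $Y$ is i.i.d. Proposition 4.1, applied to $(Y_{S_i})_{i\le m}$, yields independent proposals $Z^1,\dots,Z^m\sim\mu_n$. The *head* $Z^i_{[1,L]}$ is known before the $i$th gap begins.

Assume that the output has been built up to that gap, from $\pi$, $Z^1,\dots,Z^{i-1}$ and noise. Let $\pi^i$ be the target past at that moment, which is independent of $Z^i$. We proceed in two stages.

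1. Draw the next $k+L$ symbols with law $\mu^{\pi^i}_{k+L}$, maximally coupling the last $L$ of them with the head. Call the extended past $\hat\pi^i$.
2. Given $\hat\pi^i$ and the head, the rest of $Z^i$ has the law $R$ obtained by conditioning $\mu_n$ on the head. Use Lemma 2.5 to turn it causally into a word with law $Q=\mu^{\hat\pi^i}_{n-L}$.

The complete output then has law $\mu_N^\pi$. Let $b(\pi)$ be the probability that $X_{S_i}\ne Z^i$ for some $i$.

If $\pi$ has the stationary law, so do $\pi^i$ and $\hat\pi^i$. The first stage then fails with probability at most $\beta_X(k)$. When it succeeds, $R$ is the conditional law given the last $L$ symbols of $\hat\pi^i$. Hence $\mathbb E[\|R-Q\|;\text{success}]\le\gamma_X(L)$. Jensen's inequality and summation over $i$ give the bound on the mean of $b$. ∎

### 5.3 Passing to a stationary coupling

We choose the parameters in the following order.

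* Take $M$ with $M/m>1-\varepsilon$.
* Using Lemma 2.4, take $k$ and $L$ with $\eta\le\varepsilon$ and $3\sqrt{\gamma_Y(L)}\le\varepsilon$.
* Take $n$ so large that $M(n-L-w)\ge(1-\varepsilon)N$ and that the probability in Proposition 4.1(3) is at least $1-\varepsilon$.

*A tower.* Let $W$ be the process, $Y$ or $X$, on whose past $b$ depends, and put $b_t=b(W_{\le t})$. With conditional expectations taken under the law of $W$, set
$$\Delta_t=\sup_{s\le t-r}\big|\mathbb E[b_t\mid W_{\le s}]-\mathbb E[b_t]\big|.$$
By reverse martingale convergence and tail triviality, we can fix $r$ so that $\mathbb E[\Delta_t]\le\varepsilon/N$.

Apply Theorem 2.3(2) to $V$. Approximate the base of the tower by a cylinder event, remove its overlaps with its shifts by fewer than $N$ steps, and shift it far into the past. This gives a cylinder event $C$ with the following properties. The events $C_t=\{\theta^tV\in C\}$ satisfy $C_s\cap C_t=\emptyset$ for $0<|s-t|<N$; we have $N\,\mathbb P[C_0]\ge1-\varepsilon$; and $C_t$ depends only on $V_{\le t-r-N}$.

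*The coupling.* Let $Y\sim\nu$, and draw $X_{\le0}$ independently with its stationary law. Declare $0$ to be an *epoch*, and proceed at each epoch $\tau$ as follows, always with fresh noise.

* If $C_\tau$ occurs, generate $X_{(\tau,\tau+N]}$ by Lemma 5.2, with pasts $Y_{\le\tau}$ and $X_{\le\tau}$. The next epoch is $\tau+N$.
* Otherwise, draw $X_{\tau+1}$ from $\mu_1^{X_{\le\tau}}$. The next epoch is $\tau+1$.

By disjointness, every $t\ge0$ for which $C_t$ occurs is an epoch.

Put $\mathcal H_t=\sigma(Y_{\le t},X_{\le t})$. The coupling is causal, so for each epoch $\tau$ the future of $Y$ has conditional law $\nu^{Y_{\le\tau}}$ given $\mathcal H_\tau$. The next epoch is $\mathcal H_\tau$-measurable, and the symbols of $X$ up to it follow $\mu^{X_{\le\tau}}$.

It follows that, for a bounded cylinder function $g$ of $X$, the values of $\mathbb E_\mu[g\mid X_{\le s}]$ at successive epochs form a martingale that eventually equals $g$. Hence the entire future of $X$ has conditional law $\mu^{X_{\le\tau}}$ given $\mathcal H_\tau$. In particular, $X\sim\mu$.

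*The error at the start of a block.* Let $t\ge r+N$, and let $\tau$ be the first epoch not before $t-r-N$. Then $\tau\le t-r$ and $C_t\in\mathcal H_\tau$. The preceding paragraphs give $\mathbb E[b_t\mid\mathcal H_\tau]\le\eta+\Delta_t$, whence $\mathbb E[b_t;C_t]\le2\varepsilon/N$.

Write $\Xi_t$ for the contents of $(Y,X)$ in the slots $t+S_1,\dots,t+S_m$. By Lemma 5.2, for every set $E$,
$$\big|\mathbb P[C_t\cap\{\Xi_t\in E\}]-\mathbb P[C_0]\,\Gamma[E]\big|\le2\varepsilon/N.\tag{5.1}$$

Let $\lambda'$ be a limit point of the Cesàro averages of the shifts of this coupling. Then $\lambda'\in\mathcal C$. Since (5.1) concerns cylinder events, it holds under $\lambda'$ for every $t\in\mathbb Z$.

*Conclusion.* Call $j\in[1,N]$ *good* if $[j,j+w)$ lies in a slot $S_i$ with $i\in\mathcal M$, beyond the first $L$ positions of that slot. At least $(1-\varepsilon)N$ values of $j$ are good. The corresponding events $C_{-j}$ are disjoint and have total probability at least $1-2\varepsilon$.

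Let $D$ depend only on the coordinates in $[0,w)$. For good $j$, Lemma 5.1, Proposition 4.1(1) and (5.1) give
$$\big|\lambda'[C_{-j}\cap D]-\mathbb P[C_0]\,\lambda[D]\big|\le3\varepsilon/N .$$
Summing over good $j$ yields $|\lambda'[D]-\lambda[D]|\le5\varepsilon$.

On $C_{-j}$ with $j$ good, define $f(V)$ by applying $F$ (if $V=Y$) or $G$ (if $V=X$) to the slots of $V$ in the block $(-j,N-j]$, and reading off the symbol at time $0$. Elsewhere let $f$ be constant. Then $f$ depends on finitely many coordinates. By Proposition 4.1(3) and (5.1),
$$\lambda'[V_0^*\ne f(V)]\le2\varepsilon+\varepsilon+2\varepsilon .$$
This proves Proposition 3.2, and with it Theorem 3.1. ∎

## 6 Failure for Bernoulli Processes

**Theorem 6.1.** *There is a finite-valued Bernoulli process that admits no unilateral isomorphism onto any i.i.d. process.*

The example hides messages at places that are disclosed only much later. For a unilateral isomorphism, an approximate inverse with a finite window cannot concentrate its errors on those places. The messages can therefore be read from the output, and they turn out to be too redundant for the output to be i.i.d.

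We first give an example with a countable alphabet. Its ingredients include two standard devices, one-time pads and polynomial fingerprints.

### 6.1 The construction

Fix a large integer $q_1$, and put $q_{j+1}=q_j^4$ and $\ell_j=q_j^5$, so that $\ell_{j+1}=\ell_j^4$. Choose primes $P_j\in(2\ell_j^8,4\ell_j^8)$.

We take $q_1$ so large that $\sum_jq_j/\ell_j\le1/100$, and that there are maps $\mathrm{Enc}_j:\mathbb Z/P_j\to\{0,1\}^{q_j}$ whose values at distinct points differ in at least $q_j/4$ places. Such maps exist by the Gilbert–Varshamov bound, since $\log P_j=O(\log q_j)$.

*Marks.* Let $(R_s)_{s\in\mathbb Z}$ be i.i.d. With probability $1/\ell_j$, for $j\ge1$, the symbol $R_s$ is a *mark of level $j$*; with the remaining probability it is blank. A mark of level $j$ carries a list of $q_j$ *pointers* $(a_i,e_i)$. The *offsets* $a_i$ are uniform on $[\ell_j^2,2\ell_j^2)$, the *pads* $e_i$ are fair bits, and all are independent. Note that $H(R_0)<\infty$.

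Pointer $i$ of a mark at $s$ *targets* the site $s-a_i$. A targeted site is *owned* by the first pointer that targets it, where pointers are ordered by $s$ and then by $i$. A given site is targeted with probability at most $1/100$.

*Messages.* A pointer of level $j+1$ has $2\ell_j^8<P_j$ possible values, which we identify with distinct elements of $\mathbb Z/P_j$. To a mark of level $j+1$ at $u$, with list $\rho_1,\dots,\rho_K$ where $K=q_{j+1}$, associate the polynomial
$$\Pi_u(z)=z^{K+1}+\sum_{i=1}^K\rho_iz^{i-1}\quad\text{over }\mathbb Z/P_j .$$
The *message* of a mark of level $j$ at $s$ is $\kappa(s)=\mathrm{Enc}_j(\Pi_u(s-u))$, where $u$ is the last mark of level $j+1$ before $s$.

*The process.* If $t$ is owned by pointer $i$ of the mark at $s$, put $B_t=e_i+\kappa_i(s)$ modulo $2$. Otherwise let $B_t$ be a fresh fair bit. Set $Y_t=(R_t,B_t)$. This process is a stationary function of an i.i.d. process, so it is Bernoulli by Theorem 2.3(4).

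**Lemma 6.2.** *For every $s$, the past $Y_{<s}$ is independent of the levels and offsets of the marks at times $\ge s$, including the information on which of these times are blank.*

*Proof.* Condition on $R_{<s}$ and on these levels and offsets. Whether a site $t<s$ is owned by a mark before $s$ is determined by $R_{<s}$, and if it is, so is $B_t$.

Each remaining site before $s$ carries either a fresh bit or a bit $e_i+\kappa_i(s')$ with $s'\ge s$. Distinct sites use distinct pointers. Since $\kappa(s')$ depends only on $R_{<s'}$, revealing the pads in the order of $s'$ shows that all these bits are independent and fair. The conditional law of $Y_{<s}$ thus depends on $R_{<s}$ alone. ∎

**Lemma 6.3.** *Consider marks of level $j+1$ at $u$ and $u'$, possibly from different realisations, which differ in position or in list. Let $\Pi$ and $\Pi'$ be their polynomials. At most $q_{j+1}$ integers $s$ satisfy both $0<s-u,\,s-u'\le\ell_{j+1}^2$ and $\Pi(s-u)=\Pi'(s-u')$.*

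*Proof.* The admissible $s$ lie in an interval shorter than $P_j$, and if any exists then $|u-u'|<P_j$. The difference $\Pi(s-u)-\Pi'(s-u')$ is a polynomial in $s$ of degree at most $K=q_{j+1}$. If $u\ne u'$, its coefficient of $s^K$ is $(K+1)(u'-u)\ne0$. If $u=u'$, it is nonzero because the lists differ. ∎

### 6.2 There is no unilateral isomorphism

Suppose that $X=\phi(Y)$ is i.i.d. for a unilateral isomorphism $\phi$. Since $B_0$ is a function of $X$, there are $D\in\mathbb N$ and a function $g$ such that the *error set*
$$E=\{t:\ B_t\ne g(X_{[t-D,t+D]})\}$$
contains $0$ with probability at most $1/100$. Because $\phi$ is unilateral,
$$\{t\in E\}\in\sigma(Y_{\le t+D}).\tag{6.1}$$

Call a pointer *bad* if it does not own its target, or if its target lies in $E$. Call a mark of level $j$ *clean* if fewer than $q_j/8$ of its pointers are bad.

Let $s_j(t)$ be the last mark of level $j$ before $t$, and put $d_j(t)=(s_j(t),R_{s_j(t)})$. Say that $t$ is *$j$-regular* if
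$$t-s_j(t)\le\ell_j^2,\qquad s_{j+1}(t)<s_j(t),\qquad\text{and the mark at }s_j(t)\text{ is clean}.$$

**Lemma 6.4.** *Almost surely, $0$ is $j$-regular for all large $j$.*

*Proof.* The first two conditions fail with probabilities at most $\mathrm e^{-\ell_j}$ and $\ell_j/\ell_{j+1}$, respectively. Both are summable.

For the third, let $\ell_j^2>D$ and $s=s_j(0)$. Let $Z$ be the set of sites in $(s-2\ell_j^2,s-\ell_j^2]$ that lie in $E$ or are targeted by a mark before $s$. The sites that lie in $E$ or are targeted at all form an ergodic set of density at most $1/50$. Applying the ergodic theorem on $[-3\ell_j^2,0]$ gives $|Z|\le\ell_j^2/15$ for all large $j$, almost surely.

Condition on the value of $s$ and on $Y_{<s}$. By (6.1), this determines $Z$. By Lemma 6.2, the offsets at $s$ remain independent and uniform. If $|Z|\le\ell_j^2/15$, each pointer is bad with conditional probability at most $1/15+q_j/\ell_j^2\le1/10$, given the previous offsets.

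By the Azuma–Hoeffding inequality, the probability that $|Z|\le\ell_j^2/15$ and the mark is not clean is at most $\mathrm e^{-q_j/800}$. The Borel–Cantelli lemma concludes the proof. ∎

Fix $j_0$ such that $\ell_{j_0}^2>D$, that $\sum_{j\ge j_0}3/q_j\le1/100$, and that with probability at least $99/100$ the time $0$ is $j$-regular for all $j\ge j_0$.

**Lemma 6.5.** *Let $X'$ be obtained from $X$ by independently resampling one of the half-lines $(-\infty,0]$ and $(0,\infty)$. Let primes denote quantities computed from $\phi^{-1}(X')$. Then*
$$\limsup_{J\to\infty}\mathbb P[d_J(0)\ne d_J'(0)]\le3/100 .$$

*Proof.* Let $J>j_0$ and $T=\ell_{J-1}^3$. Choose $t$ independently and uniformly from $(T,2T]$ or from $(-2T,-T]$, whichever lies in the half-line where $X=X'$. Let $\Omega_0$ be the event that $t$ is $j$-regular for all $j\ge j_0$ in both copies. By stationarity, $\mathbb P[\Omega_0]\ge98/100$.

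Fix $j$ with $j_0\le j<J$. Suppose that $\Omega_0$ occurs and that $d_j(t)=d_j'(t)$, and write $s=s_j(t)$. The two marks at $s$ have the same targets and pads. The targets lie in $[t-3\ell_j^2,t]$, so $X=X'$ within distance $D$ of each of them. Hence $B=B'$ at every target outside $E\cup E'$.

Both marks are clean, so $\kappa(s)$ and $\kappa'(s)$ differ in fewer than $q_j/4$ places. The underlying elements of $\mathbb Z/P_j$ are therefore equal. By regularity, these elements are computed from $d_{j+1}(t)$ and $d_{j+1}'(t)$, whose positions are within $\ell_{j+1}^2$ of $s$.

If $d_{j+1}(t)\ne d_{j+1}'(t)$, then for each value of this pair Lemma 6.3 leaves at most $q_{j+1}$ possibilities for $s$. It thus leaves at most $q_{j+1}\ell_j^2$ possibilities for $t$. As $t$ runs through its interval, the expected number of values of the pair is at most $1+2T/\ell_{j+1}$. Consequently,
$$\mathbb P\big[\Omega_0,\ d_j(t)=d_j'(t),\ d_{j+1}(t)\ne d_{j+1}'(t)\big]\le q_{j+1}\ell_j^2\Big(\frac1T+\frac2{\ell_{j+1}}\Big)\le\frac3{q_j}.$$
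Summing over $j$ gives
$$\mathbb P[d_J(t)\ne d_J'(t)]\le\mathbb P[d_{j_0}(t)\ne d_{j_0}'(t)]+3/100 .$$

Recorded relative to $t$, the datum $d_{j_0}(t)$ is a fixed countably valued function of $\theta^tX$. It can be approximated in probability by functions of finitely many coordinates. The first term on the right therefore tends to zero as $J\to\infty$. Finally, in each copy, $\mathbb P[d_J(t)\ne d_J(0)]\le2T/\ell_J\to0$. ∎

Now obtain $X'$ from $X$ by resampling $(-\infty,0]$, and obtain $X''$ from $X'$ by resampling $(0,\infty)$. Two applications of Lemma 6.5 give
$$\mathbb P[d_J(0)=d_J''(0)]\ge9/10$$
for large $J$. However, $X''$ is independent of $X$, and $s_J(0)$ has no atom larger than $1/\ell_J$. This contradiction shows that $Y$ admits no unilateral isomorphism onto an i.i.d. process.

### 6.3 Reduction to a finite alphabet

Since $H(Y_0)<\infty$, the alphabet of $Y$ has a prefix-free binary encoding whose mean word length is less than some integer $C$. At each time $t$, push the word of $Y_t$ onto a stack, with its first letter on top. Then pop $C$ letters, using blanks if the stack runs out. Let $Y^*_t$ consist of these $C$ symbols.

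By the ergodic theorem and the construction of Loynes [13], this rule has a stationary version in which $Y_t^*$ is a function of $Y_{\le t}$ and the stack empties infinitely often.

Starting at time $t$, a reader of $Y^*$ assigns each popped letter to the most recent unfinished word. Because the encoding is prefix-free, the reader recognises when a word ends, and so recovers $Y_t$ in finite time.

Thus $Y\mapsto Y^*$ is a unilateral isomorphism, and $Y^*$ is a finite-valued Bernoulli process. A unilateral isomorphism from $Y^*$ onto an i.i.d. process would give one from $Y$, which is impossible. This completes the proof of Theorem 6.1. ∎
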